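\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath}
\usepackage{amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cc}{\Subset}
\renewcommand{\l}{{\mathcal L}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Asymptotics of the Ruelle eigenvalue sequence]{On the asymptotics
of the Ruelle eigenvalue sequence}
\author{Claude}
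\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
For every real analytic expanding circle map, and almost every weight
holomorphic on a suitable neighbourhood of the circle, we show that the
Ruelle eigenvalue sequence obeys a Weyl law: $|\lambda_n|^{1/n}$ converges
to a limit in $(0,1)$. The limit is given by an energy minimisation
problem. The same law is proved for polynomials, and for an open set of
holomorphic map systems on the disc.
\end{abstract}

\maketitle

\section{Introduction}

Let $T_1,\ldots,T_k$ be holomorphic maps taking a domain $D\subset\C$ into a
compact subset of itself, and let $w_1,\ldots,w_k$ be holomorphic on $D$.
Ruelle \cite{Rue} proved that the transfer operator
$\l f=\sum_i w_i\cdot f\circ T_i$ is nuclear. Bandtlow and Jenkinson
\cite{BJ1} showed that its eigenvalues $\lambda_1,\lambda_2,\ldots$, the
\emph{Ruelle eigenvalue sequence}, are the same on a large class of function
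spaces. They also showed that if $D$ is the unit disc, and the $T_i$ map it
into the disc of radius $r$, then
\begin{equation}\label{bj}
|\lambda_n|\le W n^{1/2}r^{(n-1)/2},\qquad W=\sup_D\sum_i|w_i|,
\end{equation}
and suggested that such bounds be sharpened by a better choice of space
(see also \cite{BJ2}).

These eigenvalues are the resonances which govern the decay of correlations,
so one would like to know their true asymptotics. There is no universal lower
bound: the Perron--Frobenius operator of the doubling map on the circle has
only one non-zero eigenvalue. Naud \cite{Nau1} showed that the exponential
order of decay is optimal for a dense set of transfer operators. Bandtlow and
Naud \cite{BN} found a dense set of analytic expanding circle maps for which
$\limsup_n|\lambda_n|\exp(n^{1+\eps})>0$ for all $\eps>0$, and
J\'ez\'equel \cite{Jez} proved an analogue for Anosov diffeomorphisms of the
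two-torus. These results, which adapt a method of Christiansen \cite{Chr},
concern the order of decay and do not identify a rate. To our knowledge the
rate has been found only for special systems, such as Blaschke products
\cite{BJS}, quadratic polynomials with a particular weight \cite{LSY}, and the
Gauss map \cite{Alk}.

Here we determine the rate for typical weights. We work with the map
$F:U\to D$, where $U\cc D$, whose inverse branches are the $T_i$. Thus the
images $T_i(D)$ are to be disjoint, but we allow $D$ to be multiply connected,
and $F$ to be any finite branched covering. The weight is a holomorphic
function $w$ on $U$. Let $g$ be the Green function of $D$, and set
\begin{equation}\label{kappaintro}
\kappa=\min_\nu\iint g(x,y)\,d\nu(x)\,d\nu(y)\,,
\end{equation}
the minimum being over those probability measures $\nu$ on $\overline U$ for
which $\nu$ and $F_*\nu$ give the same integral to every harmonic function on
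$D$. We first show (Theorem \ref{upper}) that for \emph{every} weight
\begin{equation}\label{upperintro}
|\lambda_1\cdots\lambda_n|\le e^{-(\kappa/2+o(1))n^2}\,.
\end{equation}
Call the system \emph{balanced} if the Euler--Lagrange equation for
(\ref{kappaintro}) holds on the whole of $\partial U$. Our main result
(Theorem \ref{weyl}) is that for a balanced system, \emph{almost every} weight
satisfies the Weyl law
\begin{equation}\label{weylintro}
\lim_{n\to\infty}|\lambda_n|^{1/n}=e^{-\kappa},\quad\text{that is,}\quad
\#\{n:|\lambda_n|\ge\rho\}\sim\frac1\kappa\log\frac1\rho
\quad\text{as }\rho\to0\,.
\end{equation}
In particular, no choice of function space can improve the exponent in
(\ref{upperintro}). Here `almost every' refers to a Gaussian measure, which
may be concentrated as close as we please to any given weight.

We go on to prove (Theorem \ref{circle}) that \emph{every} real analytic
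expanding circle map is balanced on a family of annuli shrinking to the
circle. So (\ref{weylintro}) applies to the resonances of equilibrium states
of all such maps (Corollary \ref{circlecor}). Every polynomial is balanced on
suitable domains, and so is an open set of map systems on the disc
(Examples \ref{polyex} and \ref{ifsex}). For systems which are not balanced we
obtain only exponential bounds on both sides.

The main step is the construction, for each scale, of one weight whose
determinant is as large as (\ref{upperintro}) allows. This weight is built
from interpolation nodes, and its determinant is evaluated by an exact
identity (Lemma \ref{identity}). The use of nodes distributed by an
equilibrium measure comes from rational approximation \cite{Wal,Wid}, and the
action of transfer operators on Cauchy kernels was exploited in \cite{LSY}.
The principle that small random perturbations of a non-selfadjoint operator
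produce a Weyl law is due to Hager and Sj\"ostrand \cite{HS}, in a
semiclassical setting. For singular values of transfer operators twisted by
large random matrices, see \cite{Nau2}.

\section{Transfer operators and stationary measures}

\begin{notation}
For $\Omega\subset\C$ open, $Hol(\Omega)$ denotes the holomorphic functions on
$\Omega$, and $H^\infty(\Omega)$ the bounded ones. A bounded domain $D$ is
\emph{analytic} if $\partial D$ consists of finitely many disjoint real
analytic Jordan curves. In this case $H^2(D)$ is its Hardy space, $h(D)$ is
the space of real functions continuous on $\overline D$ and harmonic on $D$,
and $g(x,y)=-\log|x-y|+O(1)$ is its Green function. For a measure $\nu$ put
\begin{align*}
G\nu(x)&=\int g(x,y)\,d\nu(y), & \E(\nu)&=\int G\nu\,d\nu,\\
u^\nu(x)&=-\int\log|x-y|\,d\nu(y), & I(\nu)&=\int u^\nu\,d\nu\,.
\end{align*}
The quadratic form $\E$ is positive definite. For this and other standard
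potential theory see \cite{ST}.

The functions harmonic near $\overline D$ are dense in $h(D)$. A harmonic
function $v$ on a finitely connected domain can be written as
$\re f+\sum_j c_j\log|\cdot-\zeta_j|$, with $f$ holomorphic and the $\zeta_j$
outside the domain. So for $t>0$ the holomorphic function
$R=e^{tf}\prod_j(\cdot-\zeta_j)^{\lfloor tc_j\rfloor}$ has no zeros, and
\begin{equation}\label{conj}
\log|R|=tv+O(1)\quad\text{on compact sets, uniformly in }t\,.
\end{equation}
\end{notation}

\begin{defn}
Let $F:U^*\to D^*$ be a proper holomorphic map between bounded open subsets
of $\C$. Let $D\cc D^*$ be an analytic domain whose boundary contains no
critical value, and put $U=F^{-1}(D)$. If $\emptyset\ne U\cc D$ then $(F,U,D)$
is called a \emph{covering system}. Its degree is denoted by $k$.

Let $D_\eta$ be the set of points whose signed distance from $\partial D$
(negative in $D$) is less than $\eta$, and let $U_\eta=F^{-1}(D_\eta)$. We fix
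$\eta_0>0$ so small that $(F,U_\eta,D_\eta)$ is a covering system for all
$|\eta|\le\eta_0$, and $U_{\eta_0}\cc D_{-\eta_0}$.

The \emph{transfer operator} with weight $w$ is
\begin{equation}\label{trop}
\l_wf(x)=\sum_{F(y)=x}\frac{w(y)f(y)}{F'(y)}
=\frac1{2\pi i}\oint_{\partial U_\eta}\frac{w(y)f(y)}{F(y)-x}\,dy\,.
\end{equation}
The integral formula is valid for $x\in D_\eta$ when $wf$ is holomorphic near
$\overline U_\eta$. It shows that the singularities at critical values are
removable.
\end{defn}

\begin{example}
(a) If $T_1,\ldots,T_k$ are univalent near $\overline D$, and the sets
$T_i(\overline D)$ are disjoint subsets of $D$, let $F=T_i^{-1}$ on $T_i(D)$.
Then $\l_wf=\sum_iw_i\cdot f\circ T_i$ with $w_i=T_i'\cdot w\circ T_i$. This
is the operator of \cite{BJ1}, with arbitrary holomorphic $w_i$.

(b) A real analytic expanding map of $\T=\R/\Z$ defines a covering system on
suitable thin annuli in $\C/\Z$, which we identify with $\C\setminus\{0\}$.
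Changes of coordinate are harmless, because (\ref{trop}) is the push-forward
of the form $wf\,dy$. Up to sign, $\l_1$ is the Perron--Frobenius operator.
If $w>0$ on $\T$ then the ratios $\lambda_n/\lambda_1$ are the resonances of
the equilibrium state of $\log(w/|F'|)$.
\end{example}

From now on $(F,U,D)$ is a covering system.

\begin{lemma}\label{fredholm}
Let $|\eta|<\eta_0$, and let $w$ be holomorphic near $\overline U_\eta$. Then
$\l_w$ is trace class on $H^2(D_\eta)$, and
$\det(I+z\l_w)=\sum_{n\ge0}a_n(w)z^n$, where $a_0=1$ and
\begin{equation}\label{an}
a_n(w)=\frac1{n!}\oint_{(\partial U_\eta)^n}
\det\left(\frac1{F(y_b)-y_a}\right)_{a,b=1}^n\
\prod_{a=1}^n\frac{w(y_a)\,dy_a}{2\pi i}\,.
\end{equation}
The $a_n(w)$ do not change if $\eta$ is decreased, or if $w$ is multiplied by
$R/(R\circ F)$, where $R$ is holomorphic and zero-free near $\overline D_\eta$.
\end{lemma}
\begin{proof}
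Use (\ref{trop}) with $\eta$ slightly increased. This expresses $\l_w$ as an
integral of the rank one operators $f\mapsto f(y)(F(y)-\cdot)^{-1}$, which
depend continuously on $y$ in trace norm. Fredholm's formula for the trace of
the $n$-th exterior power (see \cite[Ch.~3]{Sim}) gives (\ref{an}) on the
larger contour. The contour may be moved by Cauchy's theorem, since
$U_{\eta_0}\cc D_{-\eta_0}$. Finally, $\l_{wR/(R\circ F)}=R^{-1}\l_wR$.
\end{proof}

Taking $\eta<0$, we see that $a_n$ is a homogeneous polynomial of degree $n$
on $Hol(U)$. For $w\in Hol(U)$ the \emph{Ruelle eigenvalue sequence}
$\lambda_n(w)$ lists the reciprocals of the zeros of $\det(I-z\l_w)$, with
multiplicity and by decreasing modulus, followed by zeros if necessary.

\begin{defn}
A finite signed measure $\nu$ on $\overline U$ is \emph{stationary} if
\[
\int(v-v\circ F)\,d\nu=0\quad\text{for all }v\in h(D)\,.
\]
Let $\kappa$ be the minimum of $\E(\nu)$ over all stationary probability
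measures. The system is \emph{balanced} if there are a stationary probability
measure $\nu$ on $\partial U$, a constant $c$, and $v\in h(D)$, such that
\begin{equation}\label{balanced}
G\nu=c+v-v\circ F\quad\text{on }\partial U\,.
\end{equation}
\end{defn}

Stationary measures on $\partial U$ arise from the following Markov chain: run
Brownian motion until it hits $\partial D$, then jump to one of the $k$
preimages. The jump probabilities form the set
\[
\PP=\Big\{p\in L^\infty(\partial U)\ \Big|\ p\ge0,\ \sum_{F(y)=x}p(y)=1
\text{ for a.e.\ }x\in\partial D\Big\}\,,
\]
to which we give the (metrisable) weak$^*$ topology. For an absolutely
continuous measure $\mu$ on $\partial D$, let $pF^*\mu$ be the measure
$\phi\mapsto\int\sum_{F(y)=x}p(y)\phi(y)\,d\mu(x)$ on $\partial U$.

\begin{lemma}\label{stationary}
For each $p\in\PP$ there is a unique probability measure $\mu_p$ such that
$\nu_p:=pF^*\mu_p$ is stationary, and $\mu_p$ has a positive real analytic
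density. Every stationary probability measure on $\partial U$ equals $\nu_p$
for some $p$. Moreover
\begin{equation}\label{green}
G\nu_p=u^{\nu_p}-u^{\mu_p}\ \text{ on }\overline D,\qquad
\E(\nu_p)=I(\nu_p)-I(\mu_p)\,,
\end{equation}
and both $G\nu_p\in C(\overline D)$ and $\E(\nu_p)$ depend continuously on $p$.
\end{lemma}
\begin{proof}
Let $\omega_y$ be harmonic measure in $D$ seen from $y$. A measure $\nu$ on
$\partial U$ is stationary if and only if $F_*\nu=\int\omega_y\,d\nu(y)$. The
densities of the $\omega_y$ are real analytic and positive, uniformly for
$y\in\overline U$. So if $\nu$ is a stationary probability measure then
$\mu=F_*\nu$ has a positive real analytic density, and $\nu=pF^*\mu$ for some
$p$. Conversely, for given $p$ the Markov operator
$\mu\mapsto\int\omega_y\,d(pF^*\mu)(y)$ has kernel bounded away from zero, so
it has a unique fixed probability measure.

The potentials $u^{\nu_p}$ and $u^{\mu_p}$ are continuous, since the densities
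are bounded. By stationarity they agree outside $\overline D$, hence on
$\partial D$, and (\ref{green}) follows. If $p_l\to p$ then the densities of
the $\mu_{p_l}$ are equicontinuous, and by uniqueness they converge uniformly
to that of $\mu_p$. Thus $\nu_{p_l}\to\nu_p$ weakly with uniformly bounded
densities, so the potentials converge uniformly on $\overline D$.
\end{proof}

In particular $\kappa<\infty$, while $\kappa>0$ because $g$ has a positive
lower bound on $\overline U\times\overline U$.

\begin{lemma}\label{ckappa}
If (\ref{balanced}) holds then $c=\E(\nu)=\kappa$.
\end{lemma}
\begin{proof}
Both sides of (\ref{balanced}) are harmonic on $U$ and continuous on
$\overline U$, so they agree there. Hence $\int G\nu\,d\xi=c$ for every
stationary probability measure $\xi$. Taking $\xi=\nu$ gives $\E(\nu)=c$, and
then $\E(\xi)\ge c$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{example}\label{polyex}
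Let $F$ be a polynomial of degree $k\ge2$, and let $g_F$ be the Green function
of its basin of infinity, so that $g_F\circ F=kg_F$. Choose $s$ larger than
the values of $g_F$ at the critical points, and let $D=\{g_F<ks\}$ and
$U=\{g_F<s\}$. If $\nu$ is the equilibrium measure of $\overline U$ then
$F_*\nu$ and $\int\omega_y\,d\nu(y)$ both equal the equilibrium measure of
$\overline D$, and $G\nu=ks-\max(g_F,s)$. So the system is balanced, with
$\kappa=(k-1)s$.
\end{example}

\begin{example}\label{ifsex}
Let $D$ be the unit disc, let $c_1,\ldots,c_k\in D$ be distinct, and let
$T_i=c_i+r\tau_i$ with $\tau_i\in Hol(2D)$. If $r>0$ and
$\sup_{2D}|\tau_i-\mathrm{id}|$ are small enough then the system is balanced,
and $\kappa\sim k^{-1}\log(1/r)$ as these quantities tend to zero.

To see this, we seek a stationary measure
$\nu=\sum_i(T_i)_*(f_i\,d\theta/2\pi)$, with $f_i\in C^{1/2}(\partial D)$, and
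a harmonic $v$ with mean zero boundary values in $C^{3/2}(\partial D)$, such
that $G\nu\circ T_i+v-v\circ T_i=\log(1/r)$ on $\partial D$ for each $i$.
Split each unknown and each equation into its mean and its mean zero part,
writing $f_i=\bar f_i+f_i^0$. Divide the means of these $k$ equations by
$\log(1/r)$, and note that the mean of the stationarity equation holds
automatically. We have
\[
g(T_ix,T_jy)=-\delta_{ij}\log(r|x-y|)+c_{ij}+o(1)\,,
\]
where the $c_{ij}$ are constants and the error is small with all its
derivatives. So our linear system converges in operator norm to
\[
\bar f_i=1,\qquad Zf_i^0+v=0,\qquad
\sum_if_i^0=\sum_i\bar f_i(\pi_i-1)\,.
\]
Here $\pi_i$ is the Poisson kernel at $c_i$, and $Z$ is the single layer
potential, an isomorphism between the mean zero subspaces of $C^{1/2}$ and
$C^{3/2}$. The limiting system is invertible, with solution
$f_i=k^{-1}\sum_j\pi_j>0$. Hence the original system has a positive solution
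$\nu$, of mass $k+o(1)$, which we normalise.
\end{example}

\section{Eigenvalue bounds}

\begin{lemma}\label{schwarz}
Let $\Omega$ be an analytic domain with Green function $g_\Omega$. If $\Phi$
is an alternating holomorphic function on $\Omega^n$, and $|\Phi|\le M$, then
$|\Phi(y_1,\ldots,y_n)|\le M\exp(-\sum_{a<b}g_\Omega(y_a,y_b))$.
\end{lemma}
\begin{proof}
By induction on $n$, the function $y_n\mapsto\Phi(y_1,\ldots,y_n)$ is bounded
by $M\exp(-\sum_{a<b<n}g_\Omega(y_a,y_b))$. It vanishes at
$y_1,\ldots,y_{n-1}$, so the maximum principle supplies the remaining factors.
\end{proof}

\begin{prop}\label{anbound}
For each $\eps>0$ there are $C>0$ and a compact set $E\subset U$ such that
\[
|a_n(w)|\le\big(C\sup\nolimits_E|w|\big)^n\,e^{-(\kappa/2-\eps)n^2}
\quad\text{for all }w\in Hol(U),\ n\ge1\,.
\]
\end{prop}
\begin{proof}
For small $\delta>0$, let $g_\delta(x,y)$ be the average of $g$ over the discs
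of radius $\delta$ about $x$ and $y$. This is a continuous positive
semi-definite kernel on $\overline U\times\overline U$, and it increases to
$g$ as $\delta\downarrow0$. Let $\E_\delta$ be the corresponding energy. The
stationary probability measures form a compact set, so for some $\delta$ they
all satisfy $\E_\delta\ge\kappa-\eps/2$. Consider
\[
\tfrac12\E_\delta(\xi)-\int(v-v\circ F)\,d\xi\,,
\]
where $\xi$ is a probability measure on $\overline U$ and $v\in h(D)$. This is
convex and continuous in $\xi$, and affine in $v$. Its supremum over $v$ is
infinite unless $\xi$ is stationary. By the minimax theorem \cite{Fan}, there
is a $v$ for which it is at least $\kappa/2-\eps/2$ for every $\xi$. Put
$\varphi=v-v\circ F$. Taking $\xi=n^{-1}\sum_a\delta_{y_a}$ gives
\begin{equation}\label{discrete}
n\sum_a\varphi(y_a)-\sum_{a<b}g(y_a,y_b)\le-\frac{\kappa-\eps}2\,n^2+O(n)
\quad\text{for }y_1,\ldots,y_n\in\overline U\,.
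\end{equation}

Now fix $\eta<0$ so close to $0$ that the Green function of $D_{2\eta}$ is at
least $g-\eps$ on $\overline U\times\overline U$, and let $E=\partial U_\eta$.
By Lemma \ref{fredholm} and (\ref{conj}), we may multiply $w$ in (\ref{an}) by
a function of modulus $e^{n\varphi+O(1)}$ on $E$. For fixed
$x_1,\ldots,x_n\in\partial D_\eta$, the function $\det((x_b-y_a)^{-1})$ is
alternating in $y$ and bounded by $n!\,|\eta|^{-n}$ on $D_{2\eta}^n$. Apply
Lemma \ref{schwarz} to it, set $x_b=F(y_b)$, and use (\ref{discrete}).
\end{proof}

For $w\in Hol(U)$ and $\tau\in\R$, write
\[
M_w(\tau)=\max_{|z|=e^\tau}|\det(I-z\l_w)|,\qquad
N_w(\tau)=\#\{n:|\lambda_n(w)|\ge e^{-\tau}\}\,.
\]

\begin{theorem}\label{upper}
For every $w\in Hol(U)$,
\begin{equation}\label{productbound}
\limsup_{n\to\infty}\frac1{n^2}\log|\lambda_1(w)\cdots\lambda_n(w)|
\le-\frac\kappa2\,.
\end{equation}
Moreover, as $\tau\to\infty$,
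\begin{equation}\label{jensen}
\log M_w(\tau)=\int_{-\infty}^\tau N_w(s)\,ds+O(\tau)
\le(1+o(1))\frac{\tau^2}{2\kappa}\,.
\end{equation}
\end{theorem}
\begin{proof}
Summing the bounds of Proposition \ref{anbound} gives
$\log M_w(\tau)\le(1+o(1))\tau^2/(2\kappa)$. By Jensen's formula,
\[
\int_{-\infty}^\tau N_w(s)\,ds=\sum_j\log^+(e^\tau|\lambda_j|)
\le\log M_w(\tau)\,.
\]
The sum is at least $n\tau+\log|\lambda_1\cdots\lambda_n|$, and the choice
$\tau=\kappa n$ yields (\ref{productbound}). It also follows that
$N_w(\tau)=O(\tau)$. Since $\det(I-z\l_w)=\prod_j(1-z\lambda_j)$,
\[
\log M_w(\tau)\le\sum_j\log^+(e^\tau|\lambda_j|)+N_w(\tau)\log2
+\sum_{l\ge0}e^{-l}N_w(\tau+l+1)\,,
\]
and the last two terms are $O(\tau)$.
\end{proof}

\begin{remark}
In the setting of (\ref{bj}), every probability measure on $\overline U$ has
energy at least $\log(1/r)$. So $\kappa\ge\log(1/r)$, and
(\ref{productbound}) recovers the exponential rate in (\ref{bj}). The gain can
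be arbitrarily large, as Example \ref{ifsex} shows.
\end{remark}

\section{Weights with large determinant}

In this section we construct weights for which the bound (\ref{jensen}) is
nearly attained at a prescribed scale. Their determinants will be an explicit
product, multiplied by an auxiliary determinant $\Theta$ which we now define.

Let $H=H^2(D_{\eta_0/2})$, and let $H'$ be the Bergman space of the collar
$D_{\eta_0/4}\setminus\overline D_{-\eta_0/4}$. The restriction $J:H\to H'$ is
trace class, by Cauchy's formula. The kernel
\[
K(x,y)=\frac1{2\pi i}\oint_{\partial U_{\eta_0}}
\frac{d\zeta}{(\zeta-y)(F(\zeta)-x)}
\]
is holomorphic on $D_{\eta_0}\times U_{\eta_0}$. If $\l_1$ is applied to
meromorphic functions by means of the sum in (\ref{trop}), the residue theorem
gives
\begin{equation}\label{cauchy}
\l_1\Big(\frac1{\cdot-y}\Big)=\frac1{\cdot-F(y)}+K(\cdot,y)\,.
\end{equation}

\begin{defn}
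For a complex measure $m$ on $\partial U$, define $A_m:H'\to H'$ and
$B_m:H'\to H$ by
\[
A_mu(x)=\int\frac{u(F(y))}{x-y}\,dm(y),\qquad
B_mu(x)=\int K(x,y)\,u(F(y))\,dm(y)\,.
\]
For $z\ne0$, and an invertible operator $S$ on $H$, let
\[
\Theta(z,m,S)=\det\begin{pmatrix}I+z^{-1}A_m&J\\
S^{-1}B_m&I+zS^{-1}\l_1\end{pmatrix}\,,
\]
a Fredholm determinant on $H'\oplus H$. For $p\in\PP$, let $m_p$ be the
measure $(2\pi i)^{-1}p(y)F'(y)\,dy$ on $\partial U$.
\end{defn}

Both $A_m$ and $B_m$ are integrals against $m$ of rank one operators which are
continuous in trace norm. Therefore
\begin{equation}\label{thetacont}
\Theta(z,m_l,S_l)\to\Theta(z,m,I)
\quad\text{if }m_l\to m\text{ weak}^*\text{ and }\|S_l-I\|\to0\,.
\end{equation}

Call $p\in\PP$ a \emph{selection} if $\partial D$ can be cut into finitely
many arcs $I_j$, each carrying an inverse branch $T_j$ of $F$, in such a way
that $p$ is the indicator function of $\bigcup_jT_j(I_j)$.

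\begin{lemma}\label{nonvanishing}
Every non-empty open subset of $\PP$ contains a selection $p$ such that
$\Theta(z,m_p,I)\ne0$ for some $z$ with $|z|=1$.
\end{lemma}
\begin{proof}
First let $p=1/k$ and $m=m_{1/k}$. For $f\in H$, the integrands defining
$A_mJf$ and $B_mJf$ are holomorphic in $y$ near $\overline U$. So
$A_mJ=B_mJ=0$ by Cauchy's theorem, and
\[
\begin{pmatrix}I+z^{-1}A_m&J\\B_m&I+z\l_1\end{pmatrix}
\begin{pmatrix}I&-J\\0&I\end{pmatrix}
=\begin{pmatrix}I+z^{-1}A_m&0\\B_m&I+z\l_1\end{pmatrix}.
\]
Hence $\Theta(z,m,I)=\det(I+z^{-1}A_m)\det(I+z\l_1)$. Neither factor vanishes
identically, so we can fix $z$ on the unit circle where both are non-zero.

For any $p\in\PP$, the function $s\mapsto\Theta(z,(1-s)m_p+sm_{1/k},I)$ is
entire and non-zero at $s=1$. It is therefore non-zero for all small $s>0$.
So the set of $p$ with $\Theta(z,m_p,I)\ne0$ is dense in $\PP$, and it is open
by (\ref{thetacont}). Finally, selections are dense in $\PP$: cut $\partial D$
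into short arcs, and share each arc among the $k$ branches in proportion to
the integrals of $p\circ T_i$ over it.
\end{proof}

Now let $y_1,\ldots,y_n\in\partial U$ be points whose images $x_a=F(y_a)$ are
distinct. We associate with them the following objects:
\begin{equation}\label{data}
\begin{gathered}
P=\prod_a(\cdot-y_a),\quad Q=\prod_a(\cdot-x_a),\quad\theta=P/Q,\quad
\rho_a=\operatorname*{Res}_{x_a}\theta,\\
m=\sum_a\rho_a\delta_{y_a},\qquad
Sf=\theta f-\sum_a\frac{\rho_af(x_a)}{\cdot-x_a}\quad(f\in H)\,.
\end{gathered}
\end{equation}
Note that $(Q\circ F)/P$ is holomorphic on $U^*$. Note also that $Sf$ is the
Cauchy integral of $\theta f$ over $\partial D_{\eta_0/2}$. Since the Cauchy
integral is bounded from $L^2(\partial D_{\eta_0/2})$ to $H$,
\begin{equation}\label{Sbound}
\|S-I\|\le C\sup_{\partial D_{\eta_0/2}}|\theta-1|\,.
\end{equation}

\begin{lemma}\label{identity}
Let $w=z\,(Q\circ F)/P$ with $z\ne0$. If $S$ is invertible then
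\[
\det(I+\l_w)=\pm z^n\,\Theta(z,m,S)\prod_{a<b}\frac{x_a-x_b}{y_a-y_b}\,.
\]
\end{lemma}
\begin{proof}
Define isomorphisms $X,Y:\C^n\oplus H\to H$ by
\[
X(r,f)=Q\cdot\Big(f+\sum_a\frac{r_a}{\cdot-x_a}\Big),\qquad
Y(r,f)=P\cdot\Big(f+\sum_a\frac{r_a}{\cdot-y_a}\Big)\,.
\]
Define also $\mathsf R:H'\to\C^n$, $\mathsf C:\C^n\to H'$ and
$\mathsf K:\C^n\to H$ by
\[
\mathsf Ru=(\rho_au(x_a))_a,\qquad
\mathsf Cr=\sum_a\frac{r_a}{\cdot-y_a},\qquad
\mathsf Kr=\sum_ar_aK(\cdot,y_a)\,,
\]
so that $\mathsf{CR}=A_m$ and $\mathsf{KR}=B_m$. The rational function
$\theta\cdot\mathsf Cr$ vanishes at infinity and has poles only at the $x_a$.
Moreover $\l_w(P\phi)=zQ\,\l_1\phi$ for meromorphic $\phi$. Together with
(\ref{cauchy}), these two facts give
\[
M_0:=X^{-1}Y=\begin{pmatrix}\mathsf{RC}&\mathsf RJ\\0&S\end{pmatrix},\qquad
M_1:=X^{-1}\l_wY=z\begin{pmatrix}I&0\\\mathsf K&\l_1\end{pmatrix}.
\]
With $N=\operatorname{diag}(zI,S)$ we therefore have
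\[
\det(I+\l_w)=\det(M_0^{-1}N)\,\det\big(N^{-1}(M_0+M_1)\big)\,.
\]

The first factor equals $z^n/\det(\mathsf{RC})$. The matrix $\mathsf{RC}$
expresses the basis $P/(\cdot-y_a)$ of the polynomials of degree less than $n$
in terms of the basis $Q/(\cdot-x_a)$. Relative to the monomials, these bases
have determinants $\pm\prod_{a<b}(y_a-y_b)$ and $\pm\prod_{a<b}(x_a-x_b)$
respectively. This gives the product in the statement.

For the second factor, write
\[
N^{-1}(M_0+M_1)=I+
\begin{pmatrix}z^{-1}\mathsf R&0\\0&I\end{pmatrix}
\begin{pmatrix}\mathsf C&J\\zS^{-1}\mathsf K&zS^{-1}\l_1\end{pmatrix}.
\]
The last matrix is trace class, so the determinant is unchanged if the two
matrices are interchanged. The result is $\Theta(z,m,S)$.
\end{proof}

Call an increasing sequence of positive integers \emph{slow} if the ratio of
consecutive terms tends to $1$.

\begin{lemma}\label{nodes}
Let $p$ be a selection. For each $t$ in some slow sequence there are points
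$y_1,\ldots,y_n\in\partial U$, where $n=n(t)$, such that as $t\to\infty$, in
the notation of (\ref{data}),
\begin{enumerate}
\item[(i)] $t^{-1}\sum_a\delta_{y_a}\to\nu_p$ weak$^*$, and
$|x_a-x_b|\ge1/(Ct)$ for $a\ne b$;
\item[(ii)] $\theta\to1$ locally uniformly on $\C\setminus\overline D$;
\item[(iii)] $m\to m_p$ weak$^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\mu=\mu_p$, and let $I_j$, $T_j$ be the arcs and branches of the
selection. We may assume that each component of $\partial D$ contains at least
two arcs. Choose a point $\zeta$ in each component of
$\C\setminus\overline D$, and on each $I_j$ a continuous branch
$\ell_{j,\zeta}(\xi)$ of $\log\frac{\zeta-T_j\xi}{\zeta-\xi}$. By stationarity
the numbers $\alpha_\zeta=\sum_j\int_{I_j}\ell_{j,\zeta}\,d\mu$ are purely
imaginary. Rotations of a torus are uniformly recurrent, so the integers $t$
for which all the numbers $t\mu(I_j)$ and $t\alpha_\zeta/(2\pi i)$ lie within
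a given distance of $\Z$ form a set with bounded gaps. Hence there is a slow
sequence along which
\[
t\mu(I_j)=n_j+o(1)\ \text{ with }n_j\in\Z,\qquad e^{t\alpha_\zeta}\to1\,.
\]

Let $\Gamma$ be a component of $\partial D$. Parametrise it by
$\gamma:\R/\Z\to\Gamma$, positively oriented and starting at an endpoint of an
arc, so that $\mu|_\Gamma=\mu(\Gamma)\gamma_*(ds)$. By Lemma \ref{stationary},
$\gamma$ extends conformally to a strip, in which the side $\im s<0$
corresponds to the exterior of $D$. Let $q=\sum_{I_j\subset\Gamma}n_j$, and
place nodes $x_a=\gamma(s_a)$ at the points $s_a=(a-\frac12)/q$,
$1\le a\le q$. Do this on every component, and put $y_a=T_j(x_a)$ if
$x_a\in I_j$. Then (i) is clear. The endpoints of the arcs have parameters
within $o(1/t)$ of $q^{-1}\Z$, so the midpoint rule gives
\begin{equation}\label{midpoint}
\sum_{x_a\in I_j}\phi(x_a)=t\int_{I_j}\phi\,d\mu+o(1)\,,
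\end{equation}
uniformly for $\phi$ in bounded subsets of $C^2(I_j)$.

For $x\notin\overline D$, stationarity says that $(x-\cdot)^{-1}$ has the same
integral for $\nu_p$ as for $\mu$. So (\ref{midpoint}) shows that
$\theta'/\theta\to0$ locally uniformly on $\C\setminus\overline D$. It also
shows that $\theta(\zeta)=e^{t\alpha_\zeta+o(1)}\to1$ at each chosen point
$\zeta$. This proves (ii).

To prove (iii), fix $\Gamma$ and consider
$\vartheta(s)=(1+e^{-2\pi iqs})\,\theta(\gamma(s))$, which is holomorphic and
zero-free on a fixed strip about the real axis. The first factor has
logarithmic derivative $\sum_{a=1}^q\pi(\cot\pi(s-s_a)-i)$. Hence
$\vartheta'/\vartheta=\sum_a\Lambda(s,x_a)$, summed over all nodes, where for
$\xi\in I_j$
\[
\Lambda(s,\xi)=\frac{\gamma'(s)}{\gamma(s)-T_j\xi}
-\frac{\gamma'(s)}{\gamma(s)-\xi}
+1_\Gamma(\xi)\,\pi\big(\cot\pi(s-\gamma^{-1}\xi)-i\big)\,.
\]
The poles of the last two terms cancel. So on a smaller strip $\Lambda$ is
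holomorphic in $s$, and uniformly bounded in $C^2(I_j)$ as a function of
$\xi$. If $\im s<0$ then $\int\Lambda(s,\xi)\,d\mu(\xi)=0$: the integrals of
the first two terms cancel by stationarity, and
$\int_0^1\cot\pi(s-s')\,ds'=i$. By analytic continuation this integral
vanishes on the whole strip. Thus $\vartheta'/\vartheta\to0$ uniformly, by
(\ref{midpoint}). Since $\vartheta(s)\to1$ for $\im s<0$ by (ii), we conclude
that $\vartheta\to1$ uniformly on the real axis. Therefore
\[
\rho_a=\frac{\gamma'(s_a)\vartheta(s_a)}{2\pi iq}
=(1+o(1))\frac{\gamma'(s_a)}{2\pi iq}\,.
\]
So for continuous $\phi$, the sum $\int\phi\,dm$ is asymptotic to a Riemann
sum for $(2\pi i)^{-1}\sum_j\int_{I_j}\phi(T_j\xi)\,d\xi=\int\phi\,dm_p$.
\end{proof}

\begin{prop}\label{extremal}
Let $\nu$ be a stationary probability measure on $\partial U$, and suppose
that $G\nu\le c+v-v\circ F$ on $\partial U$, where $c>0$ and $v\in h(D)$. For
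each $\eps>0$ there are $\eta>0$, and weights $w_t\in H^\infty(U_\eta)$
indexed by a slow sequence, such that
\[
\sup_{U_\eta}|w_t|\le e^{(c+\eps)t},\qquad
|\det(I+\l_{w_t})|\ge e^{(\E(\nu)/2-\eps)t^2}\,.
\]
\end{prop}
\begin{proof}
By Lemmas \ref{stationary} and \ref{nonvanishing}, there are a selection $p$
and a point $z$ on the unit circle such that
\[
\Theta(z,m_p,I)\ne0,\qquad\E(\nu_p)\ge\E(\nu)-\eps,\qquad
G\nu_p\le c+\frac\eps4+v-v\circ F\ \text{ on }\partial U\,.
\]
Take the nodes given by Lemma \ref{nodes}, and let $w=z\,(Q\circ F)/P$. By
(\ref{Sbound}) we have $\|S-I\|\to0$, so (\ref{thetacont}) shows that
$\Theta(z,m,S)$ has a non-zero limit. Weak convergence, and upper
semicontinuity of the logarithm, give
\[
\sum_{a<b}\log|y_a-y_b|\le-\tfrac12I(\nu_p)t^2+o(t^2)\,.
\]
The $x_a$ are separated, so the pairs with $|x_a-x_b|<\delta$ contribute only
$O(t^2\delta\log(1/\delta))$ to the corresponding sum, and
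\[
\sum_{a<b}\log|x_a-x_b|=-\tfrac12I(\mu_p)t^2+o(t^2)\,.
\]
Lemma \ref{identity} and (\ref{green}) now yield
$\log|\det(I+\l_w)|\ge\frac12\E(\nu_p)t^2-o(t^2)$.

It remains to adjust the size of $w$. Let $\Psi=u^{\nu_p}-u^{\mu_p}\circ F$, a
continuous function on $U^*$. On $\partial U$ it equals
$G\nu_p+u^{\mu_p}-u^{\mu_p}\circ F$, by (\ref{green}). Approximate
$v+u^{\mu_p}\in h(D)$ by a function $v_1$ which is harmonic near
$\overline D$. For a good enough approximation, and then for small $\eta>0$,
\[
\Psi\le c+\frac\eps2+v_1-v_1\circ F\quad\text{on }\partial U_\eta\,.
\]
Neither $y$ nor $F(y)$ approaches a node when $y\in\partial U_\eta$, so
$t^{-1}\log|w|\to\Psi$ uniformly there. Choose $R$ as in (\ref{conj}) for
$v_1$, and put $w_t=w\,(R\circ F)/R$. The determinant is unchanged, by Lemma
\ref{fredholm}. For large $t$ we have $|w_t|\le e^{(c+\eps)t}$ on
$\partial U_\eta$, and hence on $U_\eta$.
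\end{proof}

\section{The Weyl law}

\begin{defn}\label{random}
Let $w_0,e_1,e_2,\ldots\in Hol(U)$, with $\sum_j|e_j|^2$ locally bounded.
Suppose that every function holomorphic near $\overline U$ can be written as
$\sum_jb_je_j$ for some square summable complex sequence $(b_j)$. If the
$\xi_j$ are independent real standard Gaussian variables, then
\[
w=w_0+\sum_j\xi_je_j
\]
is called a \emph{random weight} on $U$. (The series almost surely converges
locally uniformly.)
\end{defn}

\begin{example}
For the $e_j$ we may take any orthonormal basis of the Bergman space of $U$,
multiplied by an arbitrarily small constant. For a map system on the unit
disc, we may take $w_i(z)=\sum_{j\ge0}\sigma_j\xi_{ij}z^j$, where
$\sigma_j>0$ and $\sigma_j^{1/j}\to1$.
\end{example}

\begin{theorem}\label{weyl}
Let $w$ be a random weight for the covering system $(F,U,D)$. If the system is
balanced then, almost surely,
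\[
\lim_{n\to\infty}|\lambda_n(w)|^{1/n}=e^{-\kappa}\,.
\]
Whether or not it is balanced, almost surely
$\liminf_{n\to\infty}|\lambda_n(w)|^{1/n}>0$.
\end{theorem}
\begin{proof}
Let $\nu$ and $c$ be as in Proposition \ref{extremal}. We claim that almost
surely
\begin{equation}\label{claim}
\liminf_{\tau\to\infty}\frac{\log M_w(\tau)}{\tau^2}\ge\frac{\E(\nu)}{2c^2}\,.
\end{equation}
Fix $0<\eps<\E(\nu)/2$, let $w_t$ be the weights given by Proposition
\ref{extremal}, and put $\tau=(c+\eps)t$. By Proposition \ref{anbound}, there
is a constant $C$ such that $\sum_{n>Ct}|a_n(w_t)|\le1$. So for large $t$ we
can choose $n=n(t)$, with $1\le n\le Ct$, such that
\begin{equation}\label{bigcoefficient}
\log|a_n(w_t)|\ge(\E(\nu)/2-\eps)t^2-O(\log t)\,.
\end{equation}

For a square summable sequence $b$, write $e_b=\sum_jb_je_j$. The map sending
$f\in H^\infty(U_\eta)$ to the sequence $b$ of least norm with $e_b=f$ is
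linear and has closed graph. Hence $w_t=e_b$ with $\|b\|\le C'e^\tau$. The
real sequences $b^\phi=\frac12(e^{-i\phi}b+e^{i\phi}\bar b)$ have norm at most
$\|b\|$, and $a_n(e_{b^\phi})$ is a trigonometric polynomial in $\phi$ whose
coefficient of $e^{-in\phi}$ is $2^{-n}a_n(w_t)$. By homogeneity, there is
therefore a real unit vector $u$ with
\[
|a_n(e_u)|\ge(2C'e^\tau)^{-n}|a_n(w_t)|\,.
\]

Decompose $w=\xi e_u+w'$, where $\xi=\sum_ju_j\xi_j$ is a standard Gaussian
variable independent of $w'$. Given $w'$, the quantity $a_n(w)$ is a
polynomial of degree $n$ in $\xi$, with leading coefficient $a_n(e_u)$. The
probability that $\xi$ lies within $t^{-3}$ of one of its roots is at most
$nt^{-3}\le Ct^{-2}$. By the Borel--Cantelli lemma, almost surely
$|a_n(w)|\ge t^{-3n}|a_n(e_u)|$ for all large $t$ in our sequence. Cauchy's
inequality and (\ref{bigcoefficient}) then give
\[
\log M_w((c+\eps)t)\ge n\tau+\log|a_n(w)|
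\ge(\E(\nu)/2-\eps)t^2-O(t\log t)\,.
\]
The function $M_w$ is increasing and the sequence is slow, so (\ref{claim})
follows on letting $\eps\to0$ through a countable set.

If the system is balanced, we may take $c=\E(\nu)=\kappa$ by Lemma
\ref{ckappa}. Then (\ref{claim}) and (\ref{jensen}) show that
$\int_{-\infty}^\tau N_w(s)\,ds\sim\tau^2/(2\kappa)$. Since $N_w$ is monotone,
this implies that $N_w(\tau)\sim\tau/\kappa$, which is equivalent to
$-\log|\lambda_n(w)|\sim\kappa n$.

In general, take $\nu=\nu_{1/k}$, $v=0$ and $c=\max G\nu$. Then (\ref{claim})
and (\ref{jensen}) give $\liminf_{\tau\to\infty}N_w(\tau)/\tau>0$, which is
the second assertion.
\end{proof}

\section{Expanding circle maps}

In this section $x$ and $y$ denote real coordinates on a cylinder. A real
analytic expanding map of $\T$ preserves a measure with positive real analytic
density \cite{Krz}. After a real analytic change of coordinate, it therefore
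preserves Lebesgue measure.

\begin{theorem}\label{circle}
Let $F$ be a real analytic expanding map of $\T$. For small $\eps>0$ there are
annuli $D^\eps$, symmetric about $\T$ and shrinking to $\T$ as $\eps\to0$, on
which $F$ defines a balanced covering system $(F,U^\eps,D^\eps)$. In a
coordinate for which $F$ preserves Lebesgue measure,
\[
D^\eps=\big\{|y|<\eps\,(b(x)+o(1))\big\},\quad\text{where }\
b=\sum_{j\ge0}\frac1{|(F^j)'|}\,,
\]
and the constant $\kappa$ equals $\pi\eps(1+o(1))$.
\end{theorem}
\begin{proof}
We first build annuli on which the balayage of Lebesgue measure almost solves
(\ref{balanced}). We then correct the error, and check that the corrected
measure is positive. All implied constants are independent of $\eps$.

\emph{The annuli.} Invariance of Lebesgue measure means that the values of
$1/|F'|$ on each fibre sum to $1$. Since $k\ge2$, it follows that $|F'|>1$.
The terms of the series for $b$ decay exponentially, and by bounded distortion
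their derivatives are uniformly bounded. So $b$ has modulus of continuity
$O(s\log(1/s))$, and clearly
\begin{equation}\label{cohom}
b-\frac{b\circ F}{|F'|}=1\,.
\end{equation}
Put $\delta=\eps\log(1/\eps)$, and let $\beta$ be the convolution of
$b(\eps\,\cdot)$ with the standard Gaussian density. Then $\beta$ is real
analytic, $\beta(x)=b(\eps x)+O(\delta)$, and each derivative of $\beta$ is
$O(\delta)$.

Being balanced is a conformally invariant property, so we may rescale by
$1/\eps$. Thus we work on $\C/\eps^{-1}\Z$ with the map
$F_\eps(z)=\eps^{-1}F(\eps z)$, and define $D=\{|y|<\beta(x)\}$. For bounded
$y$ we have
\[
F_\eps(x+iy)=F_\eps(x)+iyF'(\eps x)+O(\eps)\,,
\]
where each derivative of the error is also $O(\eps)$. By the implicit function
theorem, $U=F_\eps^{-1}(D)$ has the form $\{|y|<\alpha(x)\}$, where
$\alpha(x)=\beta(F_\eps(x))/|F'(\eps x)|+O(\eps)$ and each derivative of
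$\alpha$ is $O(\delta)$. By (\ref{cohom}),
\begin{equation}\label{gap}
\beta-\alpha=1+O(\delta)\,.
\end{equation}
So $(F_\eps,U,D)$ is a covering system, without critical points. Its local
geometry is bounded uniformly in $\eps$, so the interior and boundary
estimates for harmonic functions used below (see \cite[Ch.~6, 8]{GT}) have
uniform constants. From now on we write $F$ for $F_\eps$.

\emph{An approximate solution.} Let $h_D$ and $h_U$ be the harmonic functions
on $D$ and $U$ with boundary values $|y|$. The function $h_D-\beta(x)$
vanishes on $\partial D$, and its Laplacian is $O(\delta)$ in $C^1$. Comparison
with a quadratic function of $y$, followed by the Schauder estimates, shows
that it is $O(\delta)$ in $C^2(\overline D)$. Likewise $h_U-\alpha(x)$ is
$O(\delta)$ in $C^2(\overline U)$.

Let $\sigma$ be Lebesgue measure on $\{y=0\}$, and let $\nu_0$ be its balayage
onto $\partial U$. Then $\nu_0$ is stationary, because $\sigma$ is invariant
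and $v-v\circ F$ is harmonic on $U$. The Green potentials of $\sigma$ in $D$
and in $U$ are $\pi(h_D-|y|)$ and $\pi(h_U-|y|)$. Hence $\nu_0$ has density
$\frac12+O(\delta)$ with respect to arc length, and by (\ref{gap})
\[
G\nu_0=\pi(h_D-h_U)=\pi-e\quad\text{on }U\,,
\]
where $e$ is harmonic and $\|e\|_{C^2(\overline U)}=O(\delta)$.

\emph{The correction.} Give the Sobolev space $H^1_0(D)$ the Dirichlet inner
product. Let $\mathcal S$ be the subspace of those functions which on $U$ have
the form $v-v\circ F$, with $v$ harmonic and of finite Dirichlet integral on
$D$. Since $\|\nabla(v\circ F)\|_{L^2(U)}=\sqrt k\,\|\nabla v\|_{L^2(D)}$,
\begin{equation}\label{coercive}
\|\nabla(v-v\circ F)\|_{L^2(U)}\ge(\sqrt k-1)\|\nabla v\|_{L^2(D)}\,.
\end{equation}
Thus $\mathcal S$ is closed. Extend $e$ to a function $\tilde e\in H^1_0(D)$
which is affine on each vertical segment of $D\setminus U$. Then
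$|\nabla\tilde e|=O(\delta)$, and $D$ has area $O(1/\eps)$, so $\tilde e$ has
norm $O(\delta')$, where
\[
\delta'=\delta/\sqrt\eps=\sqrt\eps\,\log(1/\eps)\,.
\]
Let $V$ be the element of least norm in $\tilde e+\mathcal S$, extended by
zero outside $D$. Then $V$ is orthogonal to $\mathcal S$, and
\begin{equation}\label{Vequation}
V=e+v-v\circ F\quad\text{on }U
\end{equation}
for some harmonic $v$. By (\ref{coercive}), both $\nabla V$ and $\nabla v$ are
$O(\delta')$ in $L^2(D)$. Since $\mathcal S$ contains
$H^1_0(D\setminus\overline U)$, the function $V$ is harmonic on
$D\setminus\partial U$.

\emph{Pointwise bounds.} Let $B$ be a disc of radius $1/10$ centred on
$\partial D$, and let $T_1,\ldots,T_k$ be the inverse branches of $F$ on $B$.
We claim that
\[
\Xi=V+\sum_iV\circ T_i
\]
is harmonic on $B$. Indeed, let $\phi\in C_c^\infty(B)$, and let $u$ be the
harmonic function on $D$ with boundary values $\phi$. The function
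$u-\phi-\phi\circ F$ lies in $H^1_0(D)$ and equals $u-u\circ F$ on
$\partial U$. It thus belongs to $\mathcal S+H^1_0(U)$, and so is orthogonal
to $V$. Also $\int_D\nabla V\cdot\nabla u=0$, because $u$ is harmonic. By
conformal invariance of the Dirichlet integral,
$\int_B\nabla\Xi\cdot\nabla\phi=0$, which proves the claim.

On $B\cap D$, equation (\ref{Vequation}) gives
\[
kv=V+\sum_i(e+v)\circ T_i-\Xi\,.
\]
Each term on the right has gradient $O(\delta')$ in $C^1$ on the intersection
of $\overline D$ with a smaller concentric disc. For $\Xi$ and $v\circ T_i$
this is an interior estimate. For $V$ it is the boundary estimate for a
harmonic function vanishing on $\partial D$, and for $e\circ T_i$ it was shown
above. The same bound therefore holds for $\nabla v$, and in particular
$v\in h(D)$. By (\ref{Vequation}), $\nabla V$ is then $O(\delta')$ in $C^1$ up
to $\partial U$ from inside. On the other side of $\partial U$, the function
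$V$ is harmonic with the same boundary values. So the $C^{1,1/2}$ boundary
estimate shows that $\nabla V$ is continuous and $O(\delta')$ up to
$\partial U$ from outside as well.

It follows that $V=G\nu'$, where the signed measure $\nu'$ on $\partial U$ is
$1/(2\pi)$ times the jump of the normal derivative of $V$, and has density
$O(\delta')$. Orthogonality of $V$ to $\mathcal S$ means that $\nu'$ is
stationary.

\emph{Conclusion.} The stationary measure $\nu_0+\nu'$ has density
$\frac12+O(\delta')$, so it is positive for small $\eps$. Its mass is
$\eps^{-1}(1+O(\delta'))$, and its Green potential equals $\pi+v-v\circ F$ on
$\overline U$. Dividing by the mass, we obtain (\ref{balanced}) with
$c=\pi\eps(1+O(\delta'))$. By Lemma \ref{ckappa}, $\kappa=c$.
\end{proof}

\begin{cor}\label{circlecor}
Let $F$ be a real analytic expanding map of $\T$. For all small $\eps>0$,
every random weight on $U^\eps$ almost surely satisfies
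\[
\lim_{n\to\infty}|\lambda_n(w)|^{1/n}=e^{-\kappa},\qquad
\kappa=\pi\eps(1+o(1))\,.
\]
In particular, every positive real analytic weight on $\T$ is the limit,
uniformly on a complex neighbourhood of $\T$, of positive real analytic
weights which obey a Weyl law.
\end{cor}
\begin{proof}
The first assertion combines Theorems \ref{weyl} and \ref{circle}. For the
second, choose $\eps$ so small that the given weight $w_0$ is holomorphic on
$U^\eps$. By symmetry, the Bergman space of $U^\eps$ has an orthonormal basis
$(e_j)$ of functions which are real on $\T$. Almost surely, all the weights
$w_0+l^{-1}\sum_j\xi_je_j$, $l=1,2,\ldots$, obey the Weyl law, and they are
positive on $\T$ for large $l$.
\end{proof}

\begin{remark}
The exceptional set of weights cannot be removed, even among positive weights.
If $F(x)=kx$ then the annuli $D^\eps$ are round and $\kappa=\pi\eps$, while the
weight $w=1$ has only one non-zero eigenvalue.
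\end{remark}

\begin{remark}
We do not know whether $|\lambda_n(w)|^{1/n}$ converges almost surely for
systems which are not balanced. Nor does our argument cover overlapping
branches (as for the Gauss map), higher dimensions, or the case where the map
is random and the weight is fixed.
\end{remark}

\end{document}
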